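# Universally efficient local polynomial regression

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that knowing the likelihood has no first-order value for estimating a nonparametric regression function in integrated squared error. We construct one estimator, from local polynomial fits to transformations of the response, that takes no model, score estimate or smoothness level as input. It is asymptotically minimax, with the exact constant, over every Hölder class in every regular finite-dimensional family of conditional distributions. It also attains the exact local minimax risk when there is no model at all, under Hölder constraints on finitely many conditional moments. For additive errors we find a sharp threshold. The minimax risk is governed by the Fisher information when the error law varies more smoothly with the covariates than the regression function does, and by the error variance when it varies less smoothly. Finally, we show that such universal optimality is impossible for pointwise risk.

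## 1 Introduction

Let $(X_1,Y_1),\ldots,(X_n,Y_n)$ be independent copies of $(X,Y)\in[0,1]^d\times\mathbb R$, and consider estimating $f(x):=\mathbb E(Y\mid X=x)$. A statistician who knows that $Y\mid X=x$ has law $Q_{\theta(x)}$, for a specified family $(Q_\theta)$, can use the likelihood and will often improve on least squares. If $f$ is parametric and the conditional law is otherwise unrestricted, this gain is lost, because weighted least squares is then efficient (Chamberlain, 1987).

Young, Shah and Samworth (2026) showed that nonparametric regression can behave differently. Their outrigger estimator replaces the error variance by the inverse Fisher information in the pointwise risk of a local polynomial. It is minimax up to a constant factor, which is at most $1.69$ for Hölder smoothness $\beta\le1$. It requires a consistent estimate of the conditional score, and an error law that varies sufficiently smoothly with $x$ relative to $f$. The second requirement fails in scale models, for instance, where the error law is exactly as rough as $f$. This leaves a basic question: how much of the information in the conditional distribution is available to someone who does not know its form?

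For integrated risk, we show that all of it is. We construct a single estimator $\hat f$ for which
$$
\frac{\text{maximal risk of }\hat f}{\text{minimax risk of an oracle who knows the model}}\longrightarrow 1 .
$$
The oracle knows the family, the design density and the Hölder class. The estimator knows none of these, nor the number of parameters. Our results are as follows.

1. Theorem 1 assumes no model. The conditional laws need not have densities, and only finitely many conditional moments need be smooth. The estimator attains the exact local minimax risk for every such set of constraints simultaneously.
2. Theorem 2 gives the displayed limit in every regular model, for all $\beta>0$ and all $d$. The families may be discrete, skewed or heavy-tailed, with several unknown parameter functions.
3. Theorem 3 treats additive errors. The estimator is never asymptotically worse than the Gaussian minimax risk at the error variance. It attains the Fisher bound when the error law is smoother than $f$, and this condition is sharp.
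4. Proposition 4 shows that no estimator has these properties for pointwise risk.

Section 2 constructs the estimator, Section 3 states the results and Section 4 discusses their scope. The proofs are in the appendices.

### 1.1 Related work

Adaptation to an unknown error law in parametric problems goes back to Stone (1975) and Bickel (1982). For nonparametric regression, see Linton and Xiao (2007). The closest work is Young, Shah and Samworth (2026). Their results concern a fixed point, so ours do not imply them.

Exact constants for integrated risk begin with Pinsker (1980) and Efromovich and Pinsker (1984). Versions involving Fisher information are due to Golubev (1992) for additive noise and Efromovich (1996) for a specified one-parameter likelihood. Matsuda (2022) treats vector-valued Gaussian sequences. These results concern ellipsoids, where linear estimators suffice. For Gaussian noise, Donoho and Johnstone (1998) identify the minimax risk over Besov bodies, and Zhang (2005) attains it adaptively by applying the compound decision principle of Robbins (1951) to wavelet coefficients.

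We apply Robbins's principle to whole patches of the parameter function. Related ideas appear in universal denoising (Weissman et al., 2005; Sivaramakrishnan and Weissman, 2008; Frey, Manton and Zhu, 2026). Learning a denoiser by predicting held-out noisy data is the idea behind Batson and Royer (2019) and, for replicated observations with an unknown likelihood, Ignatiadis et al. (2023). Our proofs also use a simple form of paralinearisation (Bony, 1981) and linear aggregation (Nemirovski, 2000). The main new step is a lower bound showing that a learned local rule matches *all* estimators that know the model. It works by resampling the patches of a given function and gluing them back together within the Hölder class.

### 1.2 Notation

Let $\mathcal X:=[0,1]^d$ and $s_n:=n^{-2\beta/(2\beta+d)}$. For a law $P$ of $(X,Y)$, write $P_x$ for the conditional law of $Y$ given $X=x$, $f_P$ for the regression function and $p$ for the density of $X$. Define
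$$
R_n(T,P):=\mathbb E_P\int_{\mathcal X}(T-f_P)^2p,\qquad \mathcal M_n(\mathcal P):=\inf_T\sup_{P\in\mathcal P}R_n(T,P).
$$
Fix arbitrary norms $\|\cdot\|$ on $\mathbb R^d$ and $|\cdot|$ on $\mathbb R^k$, and let $\beta_0:=\lceil\beta\rceil-1$. For $\theta:\mathcal X\to\mathbb R^k$, with $\alpha$ denoting a multi-index, put
$$
[\theta]_\beta:=\max_{|\alpha|=\beta_0}\sup_{x\ne x'}\frac{|\partial^\alpha\theta(x)-\partial^\alpha\theta(x')|}{\|x-x'\|^{\beta-\beta_0}},\qquad
\|\theta\|_\beta:=[\theta]_\beta\vee\max_{|\alpha|\le\beta_0}\|\partial^\alpha\theta\|_\infty .
$$
A *Hölder class* is a set
$$
\mathcal H:=\{\theta:\|\theta\|_\beta\le L,\ \|\theta-\theta_0\|_\infty\le\delta\},\qquad\text{where }\|\theta_0\|_\beta<L\text{ and }\delta\in(0,\infty].
$$
This covers both full balls and local neighbourhoods. A function $g$ is *uniformly square integrable* (u.s.i.) under a family of laws if $\sup\mathbb E\bigl(|g|^2\mathbb 1_{\{|g|>t\}}\bigr)\to0$ as $t\to\infty$. If the family depends on $n$, we take $\limsup_n$ before letting $t\to\infty$. We write $\preceq$ for the positive semidefinite order, and $a_n\sim b_n$ if $a_n/b_n\to1$.

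## 2 The estimator

### 2.1 Motivation

Suppose that $Y\mid X=x\sim Q_{\theta(x)}$, and let $g(Y)$ be a vector of transformations of the response. Its regression function is $G(\theta(x))$, where $G(\theta):=\int g\,dQ_\theta$. On a small cube with corner $x_b$, the function $G\circ\theta$ is approximately a polynomial plus $G'(\theta(x_b))$ times the Taylor remainder of $\theta$.

Thus, once the polynomial part is removed, every coordinate of $g(Y)$ measures the same remainder, each with different noise. If the span of $g$ nearly contains the scores of the model, these measurements carry nearly all of the Fisher information.

We do not need to estimate the family in order to combine them. The best combination is the one that best predicts held-out responses, and there is a growing number of cubes from which to learn it. The polynomial part of $f$ is estimated by least squares. This ensures that we estimate the mean, which is the role played by the outrigger in Young, Shah and Samworth (2026). Its cost is negligible when the cubes are a large multiple of the usual bandwidth.

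### 2.2 Construction

Let $\mathcal G$ be any countable set of Borel functions on $\mathbb R$ that contains $\cos(qy)$ and $\sin(qy)$ for all rational $q$. A *feature vector* is a map $g=(g_1,\ldots,g_K)^\top$ with $g_1(y)=y$ and $g_2,\ldots,g_K\in\mathcal G$. Let $(e_l)$ be the orthonormal tensor Legendre basis of $L^2(\mathcal X)$, and let $\deg$ denote total degree.

A *rule* consists of a feature vector $g$, integers $0\le r<D$, and a function $\Psi_l(x,z)$ for each $l$ with $r<\deg e_l\le D$. Here $x\in\mathcal X$, and $z$ contains one vector in $\mathbb R^K$ for each such $l$. Each $\Psi_l$ is a real trigonometric polynomial with rational frequencies and coefficients. There are countably many rules, and we fix an enumeration.

**Algorithm 1.**

1. Reserve $\lceil n/\log n\rceil$ observations for validation, and use the rest for training.
2. For each $h\in\{1,\frac12,\frac14,\ldots\}$ with $h^{-d}\le n$, and each of the first $\lceil\log n\rceil$ rules, form a candidate as follows.
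   - Partition $\mathcal X$ into blocks $x_b+h\mathcal X$. On block $b$, put $U_i:=(X_i-x_b)/h$ and regress $g(Y_i)$ on $(e_l(U_i))_{\deg e_l\le D}$ by least squares, using the training data. Call the coefficients $\hat c_{b,l}\in\mathbb R^K$.
   - Set these coefficients to zero if the block is empty, or if the Gram matrix, averaged over the points in the block, has an eigenvalue below $1/2$.
   - With $Z_b:=(nh^d)^{1/2}(\hat c_{b,l})_{r<\deg e_l\le D}$, define the candidate at $x_b+hu$ to be
   $$
   \sum_{\deg e_l\le r}(\hat c_{b,l})_1\,e_l(u)+(nh^d)^{-1/2}\sum_{r<\deg e_l\le D}\Psi_l(x_b,Z_b)\,e_l(u),
   $$
   clipped to $[-\log n,\log n]$.
3. Output the candidate $\hat f$ with the smallest squared error on the validation data.

Trigonometric polynomials are used only through the following fact: those with rational frequencies and coefficients are dense in $L^2(\mu)$ for every probability measure $\mu$ on a Euclidean space. Indeed, if $w$ is orthogonal to them all, then the Fourier transform of $w\,d\mu$ vanishes on a dense set, so $w=0$.

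## 3 Main results

The following assumption is in force throughout.

**Assumption 1 (Design).** The density $p$ is continuous and strictly positive on $\mathcal X$. All distributions within a class share the same $p$, which is unknown to $\hat f$.

### 3.1 Optimality without a model

**Theorem 1.** *Let $P$ be a distribution and let $g$ be a feature vector that is u.s.i. under $(P_x)_{x\in\mathcal X}$. Suppose that $m_P(x):=\int g\,dP_x$ satisfies $\|m_P\|_\beta<L$, and that $\Sigma(x):=\mathrm{Cov}_{P_x}(g)$ is continuous and positive definite. Let $\delta_n\to0$ with $\delta_n^2/s_n\to\infty$, and define*
$$
\mathcal N_n:=\bigl\{P':\|m_{P'}\|_\beta\le L,\ \ (1-\delta_n)P_x\le P'_x\le(1+\delta_n)P_x\text{ for all }x\bigr\}.
$$
*Then*
$$
\sup_{P'\in\mathcal N_n}R_n(\hat f,P')\sim\mathcal M_n(\mathcal N_n).
$$

Taking $g(y)=y$ gives the classical problem, in which only $f$ is known to be smooth. Further features express knowledge about other aspects of the conditional law, and the norm on $\mathbb R^K$ specifies how rough each linear combination may be. The benchmark estimator knows $P$, $g$, the norm, $\beta$ and $L$. The same $\hat f$ matches it for every choice.

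### 3.2 Optimality in every regular model

Let $\Theta\subseteq\mathbb R^k$ be open, and let $(Q_{x,\theta})_{x\in\mathcal X,\theta\in\Theta}$ be a measurable family of laws on $\mathbb R$ with means $\mu(x,\theta)$.

**Assumption 2 (Regular model).** The following hold uniformly on compact subsets of $\mathcal X\times\Theta$.

- **(A2.1)** There are centred, u.s.i. scores $\ell_{x,\theta}$ such that, as $v\to0$,
$$\int\bigl\{dQ_{x,\theta+v}^{1/2}-(1+\tfrac12v^\top\ell_{x,\theta})\,dQ_{x,\theta}^{1/2}\bigr\}^2=o(|v|^2).$$
The information $I(x,\theta):=\int\ell_{x,\theta}\ell_{x,\theta}^\top\,dQ_{x,\theta}$ is continuous and positive definite.
- **(A2.2)** The response is u.s.i.
- **(A2.3)** The mean $\mu(x,\theta)$, and $\int e^{iqy}\,dQ_{x,\theta}(y)$ for each fixed $q$, have continuous $\theta$-gradients and are $\gamma$-Hölder in $(x,\theta)$ for some $\gamma>\beta$.

**Theorem 2.** *Suppose that Assumption 2 holds. Let $\mathcal H$ be a Hölder class of $\Theta$-valued functions, with $\partial_\theta\mu(x,\theta_0(x))\ne0$ for some $x$. Let $\mathcal P$ consist of the distributions with $P_x=Q_{x,\theta(x)}$ for some $\theta\in\mathcal H$. Then*
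$$
\sup_{P\in\mathcal P}R_n(\hat f,P)\sim\mathcal M_n(\mathcal P).
$$

The assumption holds for minimal exponential families with a smoothly parametrised mean and u.s.i. response, such as the gamma and beta families. It also holds for negative binomial and zero-inflated Poisson models, and for Student models with unknown location, scale and degrees of freedom above two. Since the family may depend on $x$, the oracle may in addition know an infinite-dimensional nuisance function, provided that it is smoother than $\theta$.

For example, let $Y=f(X)\exp(\varsigma W-\varsigma^2/2)$, where $f>0$ and $W\sim N(0,1)$ is independent of $X$. The error law is exactly as rough as $f$. The conditional variance is $(e^{\varsigma^2}-1)f^2$, whereas the inverse information is $\varsigma^2f^2$. The estimator exploits this difference fully, without being told that the model is multiplicative or log-normal.

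### 3.3 Additive errors and the threshold for adaptivity

Now let $Y=f(X)+\xi$, where $f\in\mathcal H$, $k=1$ and $\xi\mid X=x\sim\nu_x$ has mean zero. Write $\hat\nu_x$ for the characteristic function of $\nu_x$, $\sigma^2(x)$ for its variance and $i(x)$ for its Fisher information. We set $i(x):=\infty$ if $\nu_x$ has no absolutely continuous density.

Let $\mathcal M_n^{\mathrm G}(V)$ be the minimax risk over $\mathcal H$ when $\nu_x=N(0,V(x))$. For constant $V$, it is standard that $\mathcal M_n^{\mathrm G}(V)$ eventually lies between two multiples of $V^{2\beta/(2\beta+d)}s_n$, with constants that do not depend on $V$.

To state the threshold, fix a mean-zero law $\nu$ with variance $\sigma^2<\infty$ and Fisher information $i<\infty$. Let $\mathcal P_n(\gamma)$ be the class of distributions with $f\in\mathcal H$ and
$$
\sup_x|\sigma^2(x)-\sigma^2|\le\frac1{\log n},\qquad
\bigl\|x\mapsto\hat\nu_x(q)-\hat\nu(q)\bigr\|_\gamma\le\frac{(1+|q|)^{\gamma+1}}{\log n}\quad\text{for all }q .
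$$
These error laws are all close to $\nu$, and vary with $x$ at smoothness $\gamma$.

**Theorem 3.** *In (i) and (ii), let $(\nu_x)$ be fixed and suppose that the errors are u.s.i.*

*(i) If $\sigma^2(\cdot)$ is continuous and positive, then $\sup_{f\in\mathcal H}R_n(\hat f,P)\le\{1+o(1)\}\mathcal M_n^{\mathrm G}(\sigma^2(\cdot))$.*

*(ii) Suppose that, for some $\gamma>\beta$, the map $x\mapsto\hat\nu_x(q)$ is $\gamma$-Hölder for each $q$. Then $\sup_{f\in\mathcal H}R_n(\hat f,P)\le\{1+o(1)\}\mathcal M_n^{\mathrm G}(V)$ for every continuous, positive $V\ge1/i(\cdot)$.*

*(iii) We have*
$$
\sup_{P\in\mathcal P_n(\gamma)}R_n(\hat f,P)\sim\mathcal M_n(\mathcal P_n(\gamma))\sim
\begin{cases}\mathcal M_n^{\mathrm G}(1/i)&\text{if }\gamma>\beta,\\ \mathcal M_n^{\mathrm G}(\sigma^2)&\text{if }\gamma<\beta.\end{cases}
$$

Part (ii) needs no score estimate and no error density. If $i(\cdot)\equiv\infty$, it shows that the risk is $o(s_n)$. Part (iii) shows that an arbitrarily small but rough variation in the error law removes the entire gain, for every estimator. At $\gamma=\beta$, regular finite-dimensional families of error laws are covered by Theorem 2.

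### 3.4 Pointwise risk

**Proposition 4.** *Let $\mathcal H=\{f:\|f\|_\beta\le L\}$, let $\gamma<\beta$, and let $x_0$ be an interior point of $\mathcal X$. Let $P_0$ have $f=0$ and $\nu_x\equiv\nu$, and put $t_n:=(\sigma^2/n)^{2\beta/(2\beta+d)}$. There is $c>0$, not depending on $\nu$, such that the following holds for every $\eta\in(0,c)$. If $\mathbb E_{P_0}T_n^2\le\eta t_n$ for all large $n$, then for all large $n$,*
$$
\sup_{P\in\mathcal P_n(\gamma)}\mathbb E_P\{T_n-f_P(x_0)\}^2\ge c\,\{\log(1/\eta)\}^{2\beta/(2\beta+d)}\,t_n .
$$

Standard local polynomials have pointwise risk of order $t_n$ on this class. An estimator that attains the Fisher order at $P_0$ has $\eta$ of order $(\sigma^2i)^{-2\beta/(2\beta+d)}$. It is therefore worse than least squares elsewhere, by a factor that grows without bound with $\sigma^2i$.

## 4 Discussion

The results identify why the likelihood can be learned in nonparametric regression. The dominant error arises in many small regions, which can share one local rule. The cost of learning that rule is negligible, and the rule can be as good as any that the likelihood would suggest.

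The theorems concern attainability. We give no rate for the convergence of the risk ratios, and no closed form for the minimax constants. The enumeration in Algorithm 1 was chosen to keep the proof short, and we make no claim about its performance at practical sample sizes. A practical version would train $\Psi$ directly. It would also be interesting to extend Theorem 2 to infinite-dimensional parameters that are as rough as $f$.

## Appendix A: A comparison principle

All three theorems follow from one statement, which compares the risk of $\hat f$ in one model with the minimax risk in a possibly different model.

Fix a Hölder class $\mathcal H$ and a sequence $\theta_n\in\mathcal H$ converging uniformly to some $\theta$. The index $n$ may run along a subsequence. Fix also continuous functions $a:\mathcal X\to\mathbb R^k$ and $I:\mathcal X\to\mathbb R^{k\times k}$, with $I$ positive definite.

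**Condition U**, on distributions $(P_n)$. For each $\epsilon\in(0,1)$ there is a feature vector $g$ with the following properties.

- **(U1)** It is u.s.i. under $(P_{n,x})$, and $\mathrm{Cov}_{P_{n,x}}(g)$ converges uniformly to a continuous $\Sigma(x)$.
- **(U2)** We have $\int g\,dP_{n,x}=G_n(x,\theta_n(x))$. On a neighbourhood of the graph of $\theta$ in $\mathcal X\times\mathbb R^k$, the $G_n$ have bounded $\gamma$-Hölder norms for some $\gamma>\beta$, and $\partial_\theta G_n$ converges uniformly to a continuous limit. The value $A(x)$ of this limit at $(x,\theta(x))$ has first row $a(x)^\top$.
- **(U3)** For each $x$ there is a matrix $B$ such that $BA(x)$ is the identity and $B\Sigma(x)B^\top\preceq\{(1-\epsilon)I(x)\}^{-1}$.

**Condition L**, on classes $(\mathcal P_n)$. For each $\epsilon\in(0,1)$, put $\bar\theta_n:=(1-\epsilon)\theta_n+\epsilon\theta_0$. There are laws $Q_{n,x,v}$, functions $\ell_{n,x}$, and continuous $a_\epsilon$ and $I_\epsilon$ tending uniformly to $a$ and $I$ as $\epsilon\to0$, such that the following hold. For every fixed $R$, the estimates are uniform over $x\in\mathcal X$ and $|v|\le Rs_n^{1/2}$.

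- **(L1)** We have $\int\{dQ_{n,x,v}^{1/2}-(1+\frac12v^\top\ell_{n,x})\,dQ_{n,x,0}^{1/2}\}^2=o(s_n)$. Under $Q_{n,x,0}$, the function $\ell_{n,x}$ is centred and u.s.i., and its covariance converges to $I_\epsilon(x)$.
- **(L2)** The mean of $Q_{n,x,v}$ minus that of $Q_{n,x,0}$ is $a_\epsilon(x)^\top v+o(s_n^{1/2})$.
- **(L3)** For large $n$, the class $\mathcal P_n$ contains the distribution with conditional laws $Q_{n,x,v(x)}$ whenever $\|v\|_\infty\le Rs_n^{1/2}$ and $\bar\theta_n+v\in\mathcal H$.

**Proposition 5.** *Under Conditions U and L,*
$$\limsup_{n\to\infty} s_n^{-1}\{R_n(\hat f,P_n)-\mathcal M_n(\mathcal P_n)\}\le0.$$

### A.1 Patches and gluing

Set $r:=\lfloor\beta\rfloor$. For a function $\phi$ on $\mathcal X$, let $\phi^\perp$ be $\phi$ minus its $L^2$ projection onto the polynomials of degree at most $r$. Define
$$
\mathcal C:=\{\phi:\mathcal X\to\mathbb R^k:\ [\phi]_\beta\le L,\ \partial^\alpha\phi(0)=0\text{ for }|\alpha|\le\beta_0\}.
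$$
By the Arzelà–Ascoli theorem, $\mathcal C$ is compact in the norm $\|\phi\|_*:=\max_{|\alpha|\le\beta_0}\|\partial^\alpha\phi\|_\infty$. Let $T_b$ be the Taylor polynomial of $\theta_n$ at $x_b$ of degree $\beta_0$. The *patch* of $\theta_n$ on block $b$ is
$$
\phi_b(u):=h^{-\beta}(\theta_n-T_b)(x_b+hu),
$$
and it belongs to $\mathcal C$.

**Lemma 6 (Gluing).** *Let $\chi:\mathcal X\to[0,1]$ be smooth and vanish near the boundary. There is $C_\chi$ such that the following holds for every $\eta>0$ and all sufficiently small $h$. If $t\in[0,1]$, and $\phi_b'\in\mathcal C$ satisfies $\|\phi_b'-\phi_b\|_*\le\eta$ for each $b$, then the function*
$$
\theta'(x_b+hu):=\theta_n(x_b+hu)+t\,h^\beta\chi(u)(\phi_b'-\phi_b)^\perp(u)
$$
*satisfies $\|\theta'\|_\beta\le L+C_\chi\eta$.*

*Proof.* Put $s:=\beta-\beta_0\in(0,1]$. Derivatives of order at most $\beta_0$ change by $O(h^s)$, so it suffices to bound $[\theta']_\beta$. Fix $|\alpha|=\beta_0$ and write $\Delta:=\phi_b'-\phi_b$. By the Leibniz rule,
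$$
\partial^\alpha(\chi\Delta^\perp)=\chi\,\partial^\alpha\Delta+E .
$$
Besides derivatives of $\chi$, the term $E$ involves only derivatives of $\Delta$ of order below $\beta_0$ and a polynomial with coefficients $O(\eta)$. Hence $E$ has Lipschitz constant $O(\eta)$, and it vanishes near the boundary.

For two points of block $b$ with local coordinates $u$ and $u'$, the increment of $\partial^\alpha\theta'$ is $h^s$ times
$$
\{1-t\chi(u)\}\{\partial^\alpha\phi_b(u)-\partial^\alpha\phi_b(u')\}+t\chi(u)\{\partial^\alpha\phi_b'(u)-\partial^\alpha\phi_b'(u')\}+O(\eta\|u-u'\|).
$$
The last term collects $t\{\chi(u)-\chi(u')\}\partial^\alpha\Delta(u')$ and the increment of $tE$. The first two terms form a convex combination of vectors of norm at most $L\|u-u'\|^s$. This gives the bound within a block.

The same decomposition shows that $|\partial^\alpha(\theta'-\theta_n)(x)|$ is at most $O(\eta)$ times the $s$th power of the distance from $x$ to the boundary of its block. If $x$ and $x'$ lie in different blocks, both of these distances are at most $\|x-x'\|$. This gives the bound between blocks. ∎

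### A.2 The Gaussian limit

We make the following choices, in order.

1. Fix $\epsilon\in(0,1/2)$, and take $\chi$ as in Lemma 6 with $\int(1-\chi^2)\le\epsilon$.
2. Take $\eta>0$ with $C_\chi\eta\le\epsilon(L-\|\theta_0\|_\beta)$. Partition $\mathcal C$ into Borel cells $\mathcal C_1,\ldots,\mathcal C_N$ of $\|\cdot\|_*$-diameter at most $\eta$. Let $J_b$ be the index of the cell containing $\phi_b$.
3. Fix $\tau_0\ge1$, and take a dyadic $h=h_n$ with $\tau_0^2\le nh^{2\beta+d}<2^{2\beta+d}\tau_0^2$.
4. Pass to a subsequence along which $nh^{2\beta+d}\to\tau^2$ and the empirical distribution of the triples $(x_b,\phi_b,J_b)$ converges weakly, to $\Pi$ say.

Note that $N$ does not depend on $\tau_0$. Under $\Pi$, the point $x$ is uniform on $\mathcal X$ and $\phi$ lies in the closure of $\mathcal C_J$. Below, $C$ denotes constants that do not depend on $\epsilon$, $\chi$, $\eta$, $N$ or $\tau$.

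Draw $(x,\phi,J)\sim\Pi$ and put $\psi:=a(x)^\top\phi^\perp$. For $t>0$, consider the white noise observation
$$
dZ^{(t)}(u)=\tau\{t\,p(x)I(x)\}^{1/2}\phi^\perp(u)\,du+dW(u),\qquad u\in\mathcal X .
$$
Define the Bayes risks
$$
\mathfrak B(t):=\mathbb E\bigl[p(x)\|\psi-\mathbb E(\psi\mid x,Z^{(t)})\|_2^2\bigr],\qquad
\mathfrak B_J(t):=\mathbb E\bigl[p(x)\|\psi-\mathbb E(\psi\mid x,J,Z^{(t)})\|_2^2\bigr].
$$

**Lemma 7.** *(i) For any prior on $\mathcal C$, any $x,u\in\mathcal X$ and any $t\ge1/4$, the expected posterior covariance of $\phi^\perp(u)$ given $Z^{(t)}$ has norm at most $C\tau^{-4\beta/(2\beta+d)}$.*

*(ii) We have $\mathfrak B(1-\epsilon)\le\mathfrak B_J((1-\epsilon)^2)+CN/(\epsilon\tau^2)$.*

*Proof.* (i) The functions $\phi^\perp$ have bounded $\beta$-Hölder norms. Estimate $\phi^\perp(u)$ by projecting onto polynomials of degree $\beta_0$ over a cube of side $w:=\tau^{-2/(2\beta+d)}$ that contains $u$ and lies in $\mathcal X$. The mean squared error is at most $C(w^{2\beta}+\tau^{-2}w^{-d})$, and the posterior mean does at least as well.

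(ii) Given $x$, observing $Z^{(1-\epsilon)}$ is equivalent to observing $Z'$ and $Z''$, which have independent noise and the values $t=(1-\epsilon)^2$ and $t=\epsilon(1-\epsilon)$ respectively. From $Z''$ we obtain $\psi$ plus white noise of variance at most $C/(\epsilon\tau^2)$. Project this onto the span of the $N$ functions $\mathbb E(\psi\mid x,J=j,Z')$, $j=1,\ldots,N$. The approximation error is at most $\|\psi-\mathbb E(\psi\mid x,J,Z')\|_2^2$, and the noise contributes at most $CN/(\epsilon\tau^2)$. ∎

### A.3 The upper bound

**Lemma 8.** *Under Condition U, $\limsup_n h^{-2\beta}R_n(\hat f,P_n)\le\mathfrak B(1-\epsilon)+C/\tau^2$.*

*Proof.* **Step 1: linearisation.** Take $g$ from Condition U. We may assume that $\beta<\gamma<r+1$. On block $b$, the map $x\mapsto G_n(x,T_b(x))$ has bounded $\gamma$-Hölder norm, so it is within $O(h^\gamma)=o(h^\beta)$ of a polynomial of degree at most $r$. By the mean value theorem in $\theta$, uniformly in $b$ and $u$,
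$$
\int g\,dP_{n,x_b+hu}=(\text{polynomial of degree}\le r\text{ in }u)+h^\beta\{A(x_b)\phi_b(u)+o(1)\}.\tag{1}
$$

**Step 2: one candidate.** Fix a rule $(g,r,D,\Psi)$ and consider its candidate at side length $h$. The regression functions are bounded, so for large $n$ clipping only reduces the error, and we ignore it. In local coordinates, the error on a block splits orthogonally into a polynomial of degree at most $r$ and a remainder.

Let $E_b$ be the event that block $b$ contains at least $nh^d\min p/2$ training points and that its Gram matrix has all eigenvalues at least $1/2$. Since $p$ is continuous, the population Gram matrices converge uniformly to the identity. By the Chernoff and Hoeffding inequalities, $\mathbb P(E_b^c)$ is exponentially small in $nh^d$, which is of order $h^{-2\beta}$. The fitted coefficients of $Y$ have bounded conditional second moments given the design, so $E_b^c$ contributes negligibly to the polynomial part.

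On $E_b$, each fitted coefficient of $Y$ has conditional variance at most $C/(nh^d)$. Least squares reproduces the polynomial in (1). Hence the conditional bias of each coefficient is $h^\beta$ times a bounded variable that tends to zero in probability. The polynomial part of the error therefore has expected squared norm at most $h^{2\beta}\{C/\tau^2+o(1)\}$, uniformly in $b$. Here $C$ does not depend on the rule.

Now take any sequence of blocks with $(x_b,\phi_b)\to(x,\phi)$. By (1), (U1) and the Lindeberg central limit theorem, $Z_b$ converges in law to $Z^D:=(Z_l)_{r<\deg e_l\le D}$, where
$$
Z_l\sim N\Bigl(\tau A(x)\int\phi\,e_l,\ \frac{\Sigma(x)}{p(x)}\Bigr)\quad\text{independently over }l .
$$
Since $\Psi$ is bounded and continuous, $h^{-2\beta}$ times the expected squared norm of the remainder converges to $\mathbb E\|\tau^{-1}\sum_l\Psi_l(x,Z^D)e_l-a(x)^\top\phi^\perp\|_2^2$. This limit is continuous in $(x,\phi)$, so by compactness the approximation is uniform over blocks. Averaging over the blocks, the candidate $\tilde f$ satisfies
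$$
\limsup_n h^{-2\beta}R_n(\tilde f,P_n)\le\mathbb E\Bigl[p(x)\Bigl\|\tau^{-1}\sum_l\Psi_l(x,Z^D)e_l-\psi\Bigr\|_2^2\Bigr]+\frac C{\tau^2},\tag{2}
$$
where now $(x,\phi,J)\sim\Pi$.

**Step 3: the best rule.** By density, the $\Psi_l$ can approximate $\tau\,\mathbb E(\int\psi e_l\mid x,Z^D)$ in $L^2$. Now let $D\to\infty$. By martingale convergence, the infimum over rules of the expectation in (2) is at most the Bayes risk based on $x$ and all of $(Z_l)_{\deg e_l>r}$.

Given $x$, apply the matrix $B$ of (U3) to each $Z_l$ and add independent Gaussian noise. This produces independent vectors with laws $N(\tau\int\phi e_l,\{(1-\epsilon)p(x)I(x)\}^{-1})$, which are sufficient for $Z^{(1-\epsilon)}$. So the infimum is at most $\mathfrak B(1-\epsilon)$.

**Step 4: selection.** Condition on the training data. Let $f_1,\ldots,f_M$ be the candidates, so that $M=O(\log^2n)$, and let $n'$ be the size of the validation sample. Write $f:=f_{P_n}$ and $d_j:=\int(f_j-f)^2p$. Let $W_j$ be the validation average of $\{Y-f_j(X)\}^2-\{Y-f(X)\}^2$. Then $W_j$ has mean $d_j$ and variance at most $Cd_j\log^2n/n'$.

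Put $\lambda:=1/\log n$ and $\Xi:=\sum_{j:d_j>0}(W_j-d_j)^2/(4\lambda d_j)$. Then $|W_j-d_j|\le\lambda d_j+\Xi$ for all $j$. The selected index $\hat\jmath$ therefore satisfies
$$
(1-\lambda)d_{\hat\jmath}\le(1+\lambda)\min_jd_j+2\Xi,\qquad\text{where }\ \mathbb E\,\Xi=O(n^{-1}\log^6n)=o(s_n).
$$
Each fixed rule is included in Algorithm 1 for large $n$, so the result follows from Steps 2 and 3. ∎

### A.4 The lower bound

We use the following standard form of local asymptotic normality, which is the triangular-array version of Theorem 7.2 of van der Vaart (1998). Suppose that
$$
\int\bigl\{dP_n'^{1/2}-(1+\tfrac12n^{-1/2}\lambda_n)\,dP_n^{1/2}\bigr\}^2=o(1/n).
$$
Suppose also that, under $P_n$, the function $\lambda_n$ is centred, has variance tending to $\varsigma^2$ and satisfies Lindeberg's condition. Then, under $P_n$, the log-likelihood ratio of $n$ independent observations is $n^{-1/2}\sum_i\lambda_n(X_i,Y_i)-\varsigma^2/2+o_P(1)$.

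**Lemma 9.** *Under Condition L,*
$$\liminf_n h^{-2\beta}\mathcal M_n(\mathcal P_n)\ge\mathfrak B_J((1-\epsilon)^2)-\omega(\epsilon)\tau^{-4\beta/(2\beta+d)},$$
*where $\omega$ does not depend on $\tau$, and $\omega(\epsilon)\to0$ as $\epsilon\to0$.*

*Proof.* **Step 1: the prior.** Let $\kappa$ be the largest number in $(0,1-\epsilon]$ such that $\kappa^2I_\epsilon(x)\preceq(1-\epsilon)^2I(x)$ for all $x$. Then $\kappa\to1$ as $\epsilon\to0$.

Partition $\mathcal X$ into finitely many congruent cubes $S$. Let $\pi_{S,j}$ be the law of $\phi$ under $\Pi$, given $x\in S$ and $J=j$. Independently over blocks, draw $\phi_b'\sim\pi_{S,J_b}$, where $S$ contains $x_b$. If the conditioning event is null, put $\phi_b':=\phi_b$; this affects a vanishing fraction of the blocks. Define
$$
v(x_b+hu):=\kappa h^\beta\chi(u)(\phi_b'-\phi_b)^\perp(u).
$$
Then $\bar\theta_n+v=(1-\epsilon)\theta'+\epsilon\theta_0$, where $\theta'$ is as in Lemma 6 with $t=\kappa/(1-\epsilon)$. For large $n$, our choice of $\eta$ gives $\|\bar\theta_n+v\|_\beta\le L$. Moreover, $\|\bar\theta_n-\theta_0\|_\infty\le(1-\epsilon)\delta$ and $\|v\|_\infty=O(s_n^{1/2})$. Hence $\bar\theta_n+v\in\mathcal H$, and by (L3) we have defined a prior on $\mathcal P_n$.

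**Step 2: one block.** For a prior $\pi$ on $\mathcal C$ and $x\in\mathcal X$, let $\Gamma(u;\pi,x)$ be the expected posterior covariance of $\phi^\perp(u)$ given $Z^{((1-\epsilon)^2)}$. Put
$$
\mathfrak r(\pi,x):=\kappa^2p(x)\int\chi^2(u)\,a_\epsilon(x)^\top\Gamma(u;\pi,x)\,a_\epsilon(x)\,du .
$$
As a Bayes risk, $\mathfrak r$ is concave in $\pi$. It is also continuous in $x$, uniformly over $\pi$. Indeed, a small change in $x$ makes a uniformly small $L^2$ change to the drift, and hence a small total variation change to the law of the observation, while the target is bounded.

Reveal the draws in all blocks other than $b$. We claim that the Bayes risk on block $b$ is then at least
$$
h^{2\beta+d}\{\mathfrak r(\pi_{S,J_b},x_b)-o(1)\},\tag{3}
$$
uniformly in $b$ and in the revealed values. By compactness, it is enough to prove this along a sequence of blocks that share a prior $\pi$ and satisfy $(x_b,\phi_b)\to(x,\bar\phi)$.

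For $\phi\in\mathcal C$, put $\Delta_\phi:=\kappa\chi(\phi-\bar\phi)^\perp$. Let $\mathbb P_0$ be the law of the sample with $v$ set to zero on block $b$. The remainder in (L1) contributes $O(h^d)\,o(s_n)=o(1/n)$ to the squared Hellinger approximation for one observation. Hence the log-likelihood ratio of $\phi_b'=\phi$ against $\mathbb P_0$ is
$$
\mathbb S_n(\Delta_\phi)-\tfrac12\langle\Delta_\phi,\Delta_\phi\rangle+o_{\mathbb P_0}(1),
$$
where
$$
\mathbb S_n(\Delta):=h^\beta\sum_{i:X_i\in\text{block }b}\Delta(U_i)^\top\ell_{n,X_i}(Y_i),\qquad
\langle\Delta,\Delta'\rangle:=\tau^2p(x)\int\Delta^\top I_\epsilon(x)\Delta' .
$$
By Lindeberg's theorem, the finite-dimensional distributions of $\mathbb S_n$ converge to those of the centred Gaussian process $\mathbb S$ with this covariance.

Given any estimator, subtract the regression function for $v=0$, divide by $h^\beta$ and pass to local coordinates. Project the result onto the closed convex hull of $\{a_\epsilon(x)^\top\Delta_\phi:\phi\in\mathcal C\}$, which is compact in $L^2(\mathcal X)$, and call the projection $T_n$. By (L2), the loss on the block is at least
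$$h^{2\beta+d}\bigl\{p(x)\|T_n-a_\epsilon(x)^\top\Delta_\phi\|_2^2-o(1)\bigr\}.$$

Along a further subsequence, $(T_n,\mathbb S_n)$ converges jointly in law under $\mathbb P_0$ to a limit $(T,\mathbb S)$. To see this, first use tightness on a countable dense set of $\Delta$, and then extend by the uniform $L^2$-continuity of $\mathbb S_n$. The portmanteau theorem and Fatou's lemma give
$$
\liminf_n\int\mathbb E_\phi\|T_n-a_\epsilon(x)^\top\Delta_\phi\|_2^2\,\pi(d\phi)
\ge\mathbb E\int\|T-a_\epsilon(x)^\top\Delta_\phi\|_2^2\,e^{\mathbb S(\Delta_\phi)-\langle\Delta_\phi,\Delta_\phi\rangle/2}\,\pi(d\phi).
$$
Minimising over $T$ inside the expectation shows that the right-hand side is at least the Bayes risk in the white noise experiment with drift $\tau\{p(x)I_\epsilon(x)\}^{1/2}\Delta_\phi$.

Since $\kappa^2\chi^2I_\epsilon\preceq(1-\epsilon)^2I$, that experiment can be simulated from $Z^{((1-\epsilon)^2)}$. One multiplies by a contraction matrix at each $u$, adds independent noise, and subtracts the known term involving $\bar\phi$. Its Bayes risk is therefore at least $\mathfrak r(\pi,x)/p(x)$, which proves (3).

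**Step 3: averaging.** Sum (3) over the blocks, and write $S(x)$ for the cube containing $x$. The boundaries of the cubes are $\Pi$-null, so
$$
\liminf_nh^{-2\beta}\mathcal M_n(\mathcal P_n)\ge\mathbb E\,\mathfrak r(\pi_{S(x),J},x).
$$
Replace the second argument by the centre of $S(x)$, apply concavity in $\pi$, and restore the second argument. The two replacements cost an amount that vanishes as the cubes shrink. The lower limit is therefore at least $\mathbb E\,\mathfrak r(\Pi(\cdot\mid x,J),x)$.

If we replace $\kappa$ and $\chi$ by $1$, and $a_\epsilon$ by $a$, this quantity becomes $\mathfrak B_J((1-\epsilon)^2)$. By Lemma 7(i), the change is at most
$$
C\Bigl\{1-\kappa^2+\int(1-\chi^2)+\|a_\epsilon-a\|_\infty\Bigr\}\tau^{-4\beta/(2\beta+d)},
$$
which has the required form. ∎

### A.5 Proof of Proposition 5

Suppose that the normalised difference exceeds some $c>0$ along a subsequence, and make the choices of Section A.2 within it. We have $h^{2\beta}/s_n\to\tau^{4\beta/(2\beta+d)}$. Lemmas 7(ii), 8 and 9 therefore give
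$$
c\le\omega(\epsilon)+C(1+N/\epsilon)\,\tau_0^{-2d/(2\beta+d)} .
$$
Choose $\epsilon$ with $\omega(\epsilon)<c/2$. This fixes $N$, and a sufficiently large $\tau_0$ then gives a contradiction. ∎

## Appendix B: Proofs of the main results

In each proof, we take $P_n$ whose risk under $\hat f$ is within $o(s_n)$ of the supremum, and let $\theta_n$ be its parameter function. By the Arzelà–Ascoli theorem, every subsequence has a further subsequence along which $\theta_n$ converges uniformly. It thus suffices to verify Conditions U and L along such subsequences.

Proposition 5 then bounds a difference of risks by $o(s_n)$. To pass to ratios, we need the minimax risks to be at least a multiple of $s_n$. Take $\theta_n\equiv\theta_0$, $h\asymp n^{-1/(2\beta+d)}$ and $v(x_b+hu)=\pm c'h^\beta\chi(u)e$, where $e$ is a fixed vector with $a^\top e\not\equiv0$. For small $c'$, we have $\theta_0+v\in\mathcal H$ for all choices of sign. By (L1), changing one sign moves the law of the sample by at most $1/2$ in total variation. By (L2), on a positive fraction of the blocks it changes $f$ by order $h^{2\beta+d}$ in squared norm. Assouad's lemma (Tsybakov, 2009, Theorem 2.12) gives the required bound.

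**Proof of Theorem 1.** Take $k=K$, $\theta_0=m_P$, $\delta=\infty$ and $\theta_n=m_{P_n}$. Let $a$ be the first standard basis vector and let $I:=\Sigma^{-1}$. Since $\delta_n\to0$, we have $\theta_n\to\theta_0$ uniformly, and Condition U holds with $G_n(x,\theta)=\theta$.

For Condition L, put $\bar P_n:=(1-\epsilon)P_n+\epsilon P$, so that $m_{\bar P_n}=\bar\theta_n$. Choose $M_n\to\infty$ with $M_ns_n^{1/2}=o(\delta_n)$. Let $\tilde g_{n,x}$ be $g\mathbb 1_{\{|g|\le M_n\}}$, centred under $\bar P_{n,x}$. By uniform square integrability, both the covariance of $\tilde g_{n,x}$ and the matrix $F_{n,x}:=\int\tilde g_{n,x}g^\top d\bar P_{n,x}$ converge uniformly to $\Sigma(x)$. Define
$$
\ell_{n,x}:=F_{n,x}^{-1}\tilde g_{n,x},\qquad dQ_{n,x,v}:=(1+v^\top\ell_{n,x})\,d\bar P_{n,x}.\tag{4}
$$
Then $\int g\,dQ_{n,x,v}=\bar\theta_n(x)+v$ exactly, which gives (L2) with $a_\epsilon=a$. Also $\sup|v^\top\ell_{n,x}|=o(\delta_n)$, so expanding the square root gives (L1) with $I_\epsilon=\Sigma^{-1}$. Finally, $d\bar P_{n,x}/dP_x$ is within $(1-\epsilon)\delta_n$ of $1$. Hence $dQ_{n,x,v}/dP_x$ is within $\delta_n$ of $1$ for large $n$, which gives (L3). ∎

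**Proof of Theorem 2.** Put $a(x):=\partial_\theta\mu(x,\theta(x))$ and $I(x):=I(x,\theta(x))$. Condition L holds with $Q_{n,x,v}:=Q_{x,\bar\theta_n(x)+v}$, by (A2.1) and the continuity of $\partial_\theta\mu$.

For Condition U, use features consisting of $y$, sines and cosines. Then (U2) follows from (A2.3). That assumption also makes the family weakly continuous, which together with (A2.2) gives (U1).

To verify (U3), fix $x$ and work under $Q_{x,\theta(x)}$, with score $\ell$. For a bounded feature $g_j$, (A2.1) shows that the corresponding row of $A(x)$ is $\mathbb E(g_j\ell^\top)$. By density, we can choose trigonometric features and a matrix $B_0$, with zero first column, such that $B_0(g-\mathbb Eg)$ is arbitrarily close to $\ell$ in $L^2$. Then $B_0A(x)$ and $B_0\Sigma(x)B_0^\top$ are both arbitrarily close to $I(x)$. Hence $B:=\{B_0A(x)\}^{-1}B_0$ satisfies (U3) with strict inequality.

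By continuity, the same $B_0$ works on a neighbourhood of $x$. Cover $\mathcal X$ by finitely many such neighbourhoods, and pool their features. ∎

**Proof of Theorem 3.** Here $k=1$ and $a=1$. The Gaussian model with continuous variance $V>0$ satisfies Condition L with $I=1/V$. It also satisfies Condition U with the same $I$, using $g(y)=y$.

(i) Condition U holds with $g(y)=y$ and $I=1/\sigma^2(\cdot)$. Apply Proposition 5, taking $\mathcal P_n$ to be the Gaussian model.

(ii) We use a version of the variational formula for Fisher information (Huber and Ronchetti, 2009, Chapter 4). For any law $\nu_x$ and any $V>1/i(x)$, there is a trigonometric polynomial $w$ with rational frequencies such that $\mathbb Ew'(\xi)=1$ and $\mathrm{Var}\,w(\xi)<V$.

If there were not, then $\{\mathbb Ew'(\xi)\}^2\le V^{-1}\mathbb Ew^2(\xi)$ for all such $w$. The Riesz representation theorem would give $\rho$ with $\mathbb E\rho^2\le1/V$ and $\mathbb Ew'=-\mathbb E(w\rho)$. Comparing Fourier transforms, the distributional derivative of $\nu_x$ would be $\rho\nu_x$. Thus $\nu_x$ would have an absolutely continuous density with score $\rho$, and $i(x)\le1/V$, a contradiction.

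The span of the trigonometric features is translation invariant, and their means are the real and imaginary parts of $e^{iq\theta}\hat\nu_x(q)$. So (U1) and (U2) hold as in the previous proof. The fact just proved, applied with $V(x)/(1-\epsilon)$, together with the same covering argument, gives (U3) with $I=1/V(\cdot)$. Compare with the Gaussian model again.

(iii) The error laws in $\mathcal P_n(\gamma)$ converge weakly to $\nu$, uniformly in $x$, and their variances converge to $\sigma^2$. They are therefore u.s.i. The arguments for (i) and (ii) apply with $n$-dependent $G_n$, and give both upper bounds.

For the lower bounds, apply Proposition 5 with the roles reversed: Condition U in the Gaussian model, and Condition L in $\mathcal P_n(\gamma)$. Since $\mathcal M_n^{\mathrm G}$ is at most the maximal Gaussian risk of $\hat f$, it remains only to verify Condition L.

If $\gamma>\beta$, use the location family of $\nu$. It lies in the class, and is differentiable in quadratic mean with information $i$.

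If $\gamma<\beta$, define $\ell_n$ as in (4), with $g(y)=y$, base law $\nu$ and $M_n=\log n$. Let $Q_{n,x,v}$ be the law of $\bar\theta_n(x)+\zeta$, where $\zeta\sim(1+v\ell_n)\nu$. As before, (L1) and (L2) hold with $I_\epsilon=1/\sigma^2$.

For (L3), the error is $\zeta-v(x)$. Its variance is $\sigma^2+O(s_n^{1/2}\log n)$, and its characteristic function is $F_q(v(x))$, where
$$
F_q(v):=e^{-iqv}\Bigl\{\hat\nu(q)+v\int e^{iqz}\ell_n(z)\,\nu(dz)\Bigr\}.
$$
On $[-1,1]$, the derivatives of $F_q$ up to order $\lceil\gamma\rceil$ are $O((1+|q|)^{\lceil\gamma\rceil})$. Since $\|v\|_\beta\le2L$, the interpolation inequality for Hölder norms gives
$$\|v\|_\gamma=O\bigl(\|v\|_\infty^{1-\gamma/\beta}\bigr)=o(1/\log n).$$
Hence $\|F_q\circ v-F_q(0)\|_\gamma\le(1+|q|)^{\gamma+1}/\log n$ for all $q$ when $n$ is large. This proves (L3). ∎

**Proof of Proposition 4.** We use the argument of Brown and Low (1996). Let $\chi$ be a smooth, compactly supported function with $\chi(0)=1$, and put
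$$
v(x):=c_1w^\beta\chi\Bigl(\frac{x-x_0}{w}\Bigr),\qquad w^{2\beta+d}:=\frac{c_2\sigma^2\log(1/\eta)}{n}.
$$
Choose $c_1$ so that $\|v\|_\beta\le L$ whenever $w\le1$. Let $P_1$ have conditional laws $(1+v(x)\ell_n)\nu$, with $\ell_n$ as in the previous proof. Then $f_{P_1}=v$, and that proof shows that $P_1\in\mathcal P_n(\gamma)$ for large $n$.

The likelihood ratio of the two samples has second moment at most $\exp\{(1+o(1))\,n\sigma^{-2}\int v^2p\}$ under $P_0$. For a small $c_2$ not depending on $\nu$, this is eventually at most $\eta^{-1/2}$. By the Cauchy–Schwarz inequality, $(\mathbb E_{P_1}T_n)^2\le\eta^{1/2}t_n$. On the other hand,
$$v(x_0)^2=c_1^2\{c_2\log(1/\eta)\}^{2\beta/(2\beta+d)}t_n.$$
For small $\eta$, the bias of $T_n$ under $P_1$ is therefore at least $v(x_0)/2$ in absolute value, which proves the result. ∎
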